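# The non-torus set of analytic quasi-convex Hamiltonians has measure O(ε), and the chaotic region of the standard map is exponentially small

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold, Kozlov and Neishtadt conjectured that, in a generic nearly integrable system with three or more degrees of freedom, the complement of all invariant Lagrangian tori has measure of order ε. We prove the upper bound O(ε) for every analytic perturbation of every convex or quasi-convex analytic integrable Hamiltonian. The best previous bound had a logarithmic loss and required a generic perturbation independent of the actions. We also prove that the chaotic region and the metric entropy of the standard map are exponentially small in a negative power of its parameter. The main tool is a lower bound for the variation of the period in an arbitrary analytic potential well.

## 1. Results

Let $n\ge2$, let $D\subset\mathbb R^n$ be compact, and consider
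$$H(y,x)=h(y)+\varepsilon f(y,x),\qquad x\in\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n,\qquad \omega=\nabla h .$$
The functions $h,f$ are real-analytic on the complex $\varrho$-neighbourhood of $D\times\mathbb T^n$, where $h$ is bounded and $|f|\le1$. The function $f$ may depend on $\varepsilon$. We assume
$$h''(y)v\cdot v>0\quad\text{whenever } y\in D,\ v\ne0,\ \omega(y)\cdot v=0. \tag{Q}$$
This covers both convex and quasi-convex $h$.

A *KAM torus* is an analytic embedded invariant Lagrangian torus on which the flow is analytically conjugate to a Diophantine linear flow. It need not be a graph over $\mathbb T^n$. Let $\mathcal N$ be the set of points of $D\times\mathbb T^n$ lying on no KAM torus. Measure means Lebesgue outer measure.

**Theorem A.** There are $C,\varepsilon_0>0$, depending only on $h,D,\varrho$, such that $\operatorname{meas}\mathcal N\le C\varepsilon$ for $0<\varepsilon<\varepsilon_0$.

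**Theorem B.** If $n=2$ and $\omega\neq0$ on $D$, there are $a,\varepsilon_0>0$, depending only on $h,D,\varrho$, such that $\operatorname{meas}\mathcal N\le\exp(-\varepsilon^{-a})$ for $0<\varepsilon<\varepsilon_0$.

**Theorem C.** Let $F_\varepsilon$ be a real-analytic family of exact symplectic maps defined near $D\times\mathbb T^d$, where $D\subset\mathbb R^d$ is a closed ball. Suppose $F_0(y,x)=(y,x+\nabla h(y))$ with $h''>0$. Consider the analytic $d$-tori on which some iterate of $F_\varepsilon$ is analytically conjugate to a minimal translation. For small $\varepsilon>0$ they cover $D\times\mathbb T^d$ up to measure $C\varepsilon$, and up to measure $\exp(-\varepsilon^{-a})$ if $d=1$.

In particular, for the standard map
$$(y,x)\mapsto(y+\varepsilon\sin x,\ x+y+\varepsilon\sin x)\quad\text{on }\mathbb T^2,$$
the metric entropy and the area of the set with a positive Lyapunov exponent are at most $\exp(-\varepsilon^{-a})$, for some $a>0$ and all small $\varepsilon>0$.

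### Previous results

Classical KAM theory gives $\operatorname{meas}\mathcal N=O(\sqrt\varepsilon)$ [N, P]. This is sharp if only graphs are counted. The order $\varepsilon$ for generic systems with $n\ge3$ is conjectured in [AKN, Remark 6.18]. Positive measure families of tori inside resonances were constructed in [MNT].

Biasco and Chierchia [BC3] proved the bound $C\varepsilon|\log\varepsilon|^{11n+4}$ for $H=|y|^2/2+\varepsilon f(x)$ with $f$ generic. Their class requires Morse conditions at all resonances and lower bounds on all high primitive Fourier coefficients, so it contains no trigonometric polynomial. For that class and $n=2$, they obtained an exponentially small bound away from $y=0$ [BC1, BC3]. The note [BBCZ] outlines an extension of the logarithmic bound to convex $h$ and generic $f(x)$. It calls the case of action-dependent $f$, even generic, "a much more difficult problem".

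Theorem A removes the logarithm and the genericity assumption, and it allows dependence on the actions. The results of [BC1, BC3, BBCZ] do not apply to the standard map, for which the best global area bound I know is the classical $O(\sqrt\varepsilon)$.

I do not prove the lower bound in the conjecture, and the exponent $a$ is not optimized.

### Method

We use the key idea of [BC1]. Away from double resonances, averaging gives an integrable system up to an exponentially small error. Its non-degeneracy comes from analyticity and the presence of a separatrix, rather than from perturbation theory.

Section 3 makes this mechanism uniform over all analytic potentials, however degenerate. It yields Rüssmann's non-degeneracy condition in place of Kolmogorov's. To remove the logarithm, we let the order of averaging depend on the distance to the double resonances and sum over dyadic distances.

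## 2. Conventions

The letters $c,C$ denote positive constants that may change from line to line. Several arguments proceed by contradiction along a sequence of data with a parameter $L\to\infty$, and we pass to subsequences freely. Along such a sequence, a quantity is

- *polynomial* if it is $O(L^C)$ for some $C$;
- *tame* if it is $O(\exp L^C)$ for some $C$;
- *visible* if it is positive and its reciprocal is tame;
- *negligible* if it is $O(\exp(-L^C))$ for every $C$.

For functions these words refer to the supremum norm. If a nonnegative quantity is negligible along no admissible sequence, then there is a uniform $C$ such that it is at least $\exp(-L^C)$ whenever $L\ge C$.

We use two standard facts.

**(P) Propagation of smallness.** Let $g$ be holomorphic and tame on a disc of radius $r$. Suppose it is negligible on a segment of length $\delta r$ issuing from the centre, with $\delta$ visible. Then $g$ is negligible on the concentric disc of radius $(1-1/M)r$, for every polynomial $M>1$. Negligibility also propagates along chains of $O(\log L)$ uniformly overlapping discs. Both statements follow from the two-constants theorem, since the relevant harmonic measures are at least $L^{-C}$.

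**(Z) Jensen's and Cartan's estimates.** Let $|g|\le C$ on the complex $s$-neighbourhood of an interval of bounded length. Suppose $|g|\ge e^{-N}$, with $N\ge1$, somewhere in the $s/2$-neighbourhood. Then $g$ has $O(N)$ zeros in the latter, and the subset of the interval where $|g|\le t<1$ has measure at most $Ct^{c/N}$.

## 3. The period in an analytic well

Fix $0<s\le1\le B$. Let $J$ be a compact interval of length at most $B$, with complex $s$-neighbourhood $J_s$. Assume:

**(W)** $V$ is real-analytic on $J_s$, $|V|\le B$, and $V'=0$ at both ends of $J$. On some interval $[a,b]\subset J$ with $a<b$,
$$V(a)=V(b)=0,\qquad V<0\text{ on }(a,b),\qquad |V|+|V'|\ge e^{-L}.$$

Let $q_-(u)\le a$ and $q_+(u)\ge b$ be the inverse branches of $V$ starting at $a$ and $b$. They are defined for $0\le u<u_*$, where $u_*$ is the first level at which one of them meets a critical point. They stay in $J$, and $u_*\ge ce^{-2L}$. Put
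$$T(u)=\int_{q_-(u)}^{q_+(u)}\frac{dq}{\sqrt{u-V(q)}} .$$

**Theorem 1.** There is $C=C(s,B)$ such that, if (W) holds with $L\ge C$, the oscillation of $T$ on $[0,e^{-3L}]$ is at least $\exp(-L^C)$.

**Proof.** Suppose the oscillation is negligible along a sequence. Write $X=q_+-b$ and $Y=a-q_-$.

**Step 1: Abel inversion.** By (W), $V$ is monotone on each component of $\{|V|\le e^{-L}/2\}\cap[a,b]$, so each such component contains $a$ or $b$. Hence
$$ce^{-L}\operatorname{dist}(q,\{a,b\})\le|V(q)|\le C(b-a)^2\quad\text{on }[a,b],$$
and $c\le T(0)\le Ce^{L/2}$. On $\mathbb C\setminus(-\infty,0]$ define
$$\Lambda(u)=\frac2\pi\int_a^b\Big(\sqrt{u/|V|}-\arctan\sqrt{u/|V|}\Big)dq,\qquad
\Lambda'(u)=\frac1\pi\int_a^b\frac{\sqrt u\,dq}{\sqrt{|V|}\,(u+|V|)} .$$
Fubini's theorem gives
$$\Delta(u):=X(u)+Y(u)-\Lambda(u)=\frac1\pi\int_0^u\frac{T(v)-T(0)}{\sqrt{u-v}}\,dv. \tag{1}$$
For $u>0$, the function $\sqrt u\,\Lambda'$ increases and $\Lambda'/\sqrt u$ decreases. Thus
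$$\Lambda(u)/\sqrt u\ \text{ increases},\qquad cu^{3/2}\le u\Lambda'(u)\le\tfrac32\Lambda(u)\quad(0<u\le B). \tag{2}$$

**Step 2: continuation of the turning points.** *There is $\kappa=\kappa(s,B)\in(0,\frac12)$ with the following property. If $e^{-3L}\le u_0<u_*$ and $\Delta$ is negligible on $[0,u_0]$, then $q_\pm$ extend holomorphically to $|u-u_0|<\kappa u_0$, with values in $J_s$. In particular $u_*\ge(1+\kappa)u_0$.*

Put $x_0=q_+(u_0)$ and $y_0=q_-(u_0)$. By reflection we may assume $V'(x_0)\le|V'(y_0)|$. By (2), $d=u_0\Lambda'(u_0)$ is visible and at most $2B$. Define
$$\sigma(q)=q-(b-a)-\Lambda(V(q)),\qquad \tau(q)=q+(b-a)+\Lambda(V(q)).$$
The map $\sigma$ approximates the involution exchanging the turning points, which is familiar from the theory of isochronous potentials.

For a small constant $\gamma$, let $\mathcal U$ be the component containing $x_0$ of
$$\{q:\ |q-x_0|<\gamma d,\ |V(q)-u_0|<\gamma u_0\}.$$
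It is simply connected by the maximum principle, and it contains a disc of visible radius about $x_0$. For $|u-u_0|\le2\gamma u_0$ we have $\Lambda'(u)=\Lambda'(u_0)(1+O(\gamma))$. So $\mathcal U$ and $\sigma(\mathcal U)$ lie in $J_{s/4}$ if $\gamma$ is small.

Since $\sigma\circ q_+=q_-+\Delta$, the bounded function $V\circ\sigma-V$ is negligible on a segment of visible length ending at $x_0$. By (P) it is negligible on a disc of visible radius about $x_0$.

On that segment, $\sigma$ is negligibly close to a decreasing function, and $\sigma''$ is tame. Hence $\sigma'(x_0)\le1/2$, that is,
$$V'(x_0)\ge u_0/(2d). \tag{3}$$
Differentiating $V\circ\sigma-V$ at $x_0$ now gives $|\sigma'(x_0)|\le2$.

Let $\phi$ map the unit disc conformally onto $\mathcal U$, with $\phi(0)=x_0$. Put $r=1-L^{-2}$. By (P), $(V\circ\sigma-V)\circ\phi$ is negligible on $|\zeta|\le(1+r)/2$. Therefore so is $\tau\circ\sigma\circ\phi-\phi$. Koebe's distortion theorem gives
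$$|\phi(\zeta_1)-\phi(\zeta_2)|\ge L^{-C}|\phi'(0)|\,|\zeta_1-\zeta_2|\qquad(|\zeta_i|\le r),$$
and $|\phi'(0)|$ is visible. It follows that $\tau\circ\sigma\circ\phi$, and hence $\sigma\circ\phi$, is univalent on $|\zeta|<r$.

Set
$$F=\frac{\phi-x_0}{d},\qquad G=\frac{\sigma\circ\phi-\sigma(x_0)}{d},\qquad g=\frac{V\circ\phi-u_0}{u_0}.$$
These functions are bounded by a constant, $|g|\le2|F|+2|G|$, and $\max(|F|,|g|)\to\gamma$ at the unit circle.

The function $F$ is univalent. The function $g$ takes each value $O(L)$ times, by (Z), because $|V(b)-w|\ge u_0/2$ when $|w-u_0|<\gamma u_0$. Both therefore have Dirichlet integral $O(L)$. By Parseval's identity, their mean squares on $|\zeta|=r$ and on $|\zeta|=1$ differ by $O(L(1-r))=o(1)$. Consequently the mean of $|F|^{1/4}+|G|^{1/4}$ on $|\zeta|=r$ is at least $c$.

For a univalent function $k$ on the unit disc with $k(0)=0$, the circular means of $|k|^{1/4}$ are at most $C|k'(0)|^{1/4}$. This is Prawitz's inequality combined with Koebe's growth theorem [D]. Since $|G'(0)|\le2|F'(0)|$, we conclude that $|\phi'(0)|\ge cd$.

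By Koebe's quarter theorem, $\phi(\{|\zeta|<1/2\})$ contains the disc $|q-x_0|<cd$. On this disc $|V-u_0|\le u_0$. By (3) and Rouché's theorem, $q_+$ extends to $|u-u_0|<4\kappa u_0$ with values in this disc, for a constant $\kappa>0$.

On that domain, $k=V\circ\sigma\circ q_+$ is negligibly close to the identity. Thus $\sigma\circ q_+\circ k^{-1}$ is an inverse branch of $V$ on $|u-u_0|<\kappa u_0$. Its value at $u_0$ is negligibly close to $y_0$, and $|V'(y_0)|$ is visible. So this branch is $q_-$.

**Step 3: polynomial enlargement.** *If $e^{-3L}\le\rho<u_*$ and $\Delta$ is negligible on $[0,\rho]$, then for every polynomial $M$ we have $M\rho<u_*$, and $\Delta$ is negligible on $[0,M\rho]$.*

Let $u_i=(1+\kappa/4)^i\rho$ for $i\le C\log L$. Suppose $j$ is the first index at which the conclusion of Step 2 fails. Then $j\ge1$, and $\Delta$ is holomorphic and tame on the discs $|u-u_i|<\kappa u_i$ with $i<j$. In particular $u_j<u_*$. By (P), $\Delta$ is negligible on $[0,u_j]$, so Step 2 applies at $u_j$, a contradiction. The whole chain of discs is therefore available, and (P) proves the claim.

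**Step 4: linear, quadratic and flat scales.** Define
$$m_\pm(t)=\max_{j\ge1}\frac{|V^{(j)}(q_\pm(0))|}{j!}\,t^j,\qquad t_\pm(u)=\max\{t\in[0,s/2]:\ m_\pm(t)\le u\}.$$
The function $\log t_\pm$ is concave and piecewise linear in $\log u$. There are numbers $ce^{-2L}\le\alpha_\pm\le\beta_\pm$ such that its slope is $1$ for $u<\alpha_\pm$, is $1/2$ for $\alpha_\pm<u<\beta_\pm$, and is at most $1/3$ for $u>\beta_\pm$.

Let $e^{-3L}\le u<u_*$. Summing the Taylor series gives $t_+(u)\le2X(u)$. Conversely:
$$\text{if $|V|\le u$ on a segment of $J$ of length $l$ with endpoint $b$, then } l\le CL^3t_+(u). \tag{4}$$
To see this, put $l'=\min(l,s/2)$ and slit the disc $|q-b|<l'$ along the segment. Seen from $|q-b|\le l'/L^3$, the outer circle has harmonic measure $O(L^{-3/2})$. Hence $|V|\le2u$ there, and Cauchy's estimates give $m_+(l'/(2L^3))\le u$. This proves (4).

In particular,
$$X(U)\le CL^3(U/u)^{1/3}X(u)\qquad(\beta_+\le u\le U<u_*). \tag{5}$$

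Also, $V(b+t_+(\alpha_+)w)=\alpha_+(w+\sum_{j\ge2}c_jw^j)$ with $|c_j|\le1$. Rouché's theorem on $|w|=1/4$ and Schwarz's lemma show that
$$X\text{ is holomorphic on }|u|<\alpha_+/6,\qquad |X(u)|\le|u|/\alpha_+. \tag{6}$$
The corresponding statements hold for $Y$.

**Step 5: reaching the scale $\alpha=\min(\alpha_+,\alpha_-)$.** Put $r=\alpha/12$. By (6),
$$T(u)=\int_{-r}^u\frac{(X+Y)'(v)}{\sqrt{u-v}}\,dv+\int_{q_-(-r)}^{q_+(-r)}\frac{dq}{\sqrt{u+|V|}} .$$
The first term is holomorphic and tame on $|u|<r$, as the substitution $v=-r+\theta(u+r)$ shows. Let $\rho\le r$ be the minimum of $|V|$ on the second interval of integration. It is visible by (W). So $T$ is holomorphic and tame on $|u|<\rho/2$, and $T-T(0)$ is negligible on $|u|\le\rho/4$. Every Taylor coefficient of $T$ of polynomial index $j\ge1$ is therefore negligible.

Suppose $\rho\le r/8$. The $j$-th coefficient of the first term is at most a tame quantity times $(4\rho)^{-j}$. That of the second has modulus
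$$\Big|\binom{-1/2}{j}\Big|\int|V|^{-j-1/2}dq\ \ge\ \frac{c\rho}{j}(2\rho)^{-j}.$$
For a large enough polynomial $j$, the second dominates and is visible. This is a contradiction.

Hence $\rho>r/8$. By (1) and Step 3,
$$M\alpha<u_*\ \text{ and }\ \Delta\text{ is negligible on }[0,M\alpha],\quad\text{for every polynomial }M. \tag{7}$$
Since $X+Y\le B$, (2) and (7) also show that $\Lambda(M\alpha)=O(L^{-C})$ for every $C$.

**Step 6: one side has a long quadratic range.** *After reflection and passage to a subsequence, $\alpha_+/\alpha$ is polynomial and $\beta_+\ge L\alpha_+$.*

Suppose not. We may assume $\alpha=\alpha_+$, so that $\beta_+<L\alpha$.

If $\alpha_-/\alpha$ is polynomial, then also $\beta_-<L\alpha_-$. Both $X$ and $Y$ then satisfy (5) with $u=L\alpha_-$ and $U=L^{20}u$. This contradicts (2) and (7).

We may therefore assume that $\alpha_-/\alpha$ exceeds every power of $L$. Put $u=L\alpha$ and $U=Mu$, with $M$ a power of $L$ to be chosen. By (6), $\widetilde X=\Lambda-Y$ is holomorphic on the disc $|w|<8U$ slit along the negative axis.

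On the region $U/4<|w|<4U$, $|\arg w|<\pi-L^{-2}/4$, we have
$$|\widetilde X|\le CL^2\Lambda(4U)+4U/\alpha_-=o(1).$$
So $V(b+\widetilde X(w))-w$ is defined and bounded there, and it is negligible on the positive axis. By (P), it is negligible, with its derivative, on a neighbourhood of visible width of
$$\Sigma=\{U/3<|w|<3U,\ |\arg w|<\pi-L^{-2}/2\}.$$
Thus $\widetilde X$ is univalent on $\Sigma$. The distortion theorem, applied over hyperbolic distance $O(\log L)$, gives
$$|\widetilde X(w)|\le L^{C_*}X(2U)\qquad(U/2\le|w|\le2U,\ |\arg w|\le\pi-L^{-2}), \tag{8}$$
with $C_*$ independent of $M$.

As $w$ tends to a point $-v$ of the slit, the formula for $\Lambda$ gives
$$\operatorname{Re}\widetilde X(w)\to-\operatorname{meas}\{q\in[a,b]:|V(q)|<v\}+(q_-(-v)-a)\le0 .$$
Moreover $\operatorname{Re}\widetilde X\le CT(0)+1\le e^L$ throughout the slit disc.

Apply the maximum principle in the two thin sectors between the region in (8) and the slit. Seen from $|w|=U$, their short ends have harmonic measure $O(e^{-cL^2})$. Hence $\operatorname{Re}\widetilde X\le2L^{C_*}X(2U)$ on all of $|w|=U$.

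In the slit disc of radius $U$, this circle has harmonic measure $O(M^{-1/2})$ seen from $u$. Using (5), we get
$$X(u)\le CM^{-1/2}L^{C_*}X(2U)\le CL^{C_*+3}M^{-1/6}X(u).$$
This is impossible when $M$ is a large power of $L$.

**Step 7: the end of the quadratic range.** Write $\beta=\beta_+$. By Step 6,
$$V(b+t_+(\beta)w)=\beta\Big(c_1w\pm w^2+\sum_{j\ge3}c_jw^j\Big),\qquad c_1=\sqrt{\alpha_+/\beta}\le L^{-1/2},\quad|c_j|\le1 .$$
The minus sign would give $u_*<\alpha_+$, contrary to (7). So the sign is plus.

For $|u|<\beta/200$, the function $V-u$ has exactly two zeros in $|w|<1/10$, and $|V-u|\ge c\beta$ on $|w|=1/10$. For $u=0$ the zeros correspond to $a$ and $b$. For $u>0$ they correspond to $q_\pm(u)$. Therefore $T(u)=\frac12\oint(u-V)^{-1/2}dq$, with the integral taken over this circle, is holomorphic and tame on $|u|<\beta/200$.

By (P), (1) and Step 3, $U=L^{20}\beta$ is less than $u_*$, and $\Delta$ is negligible on $[0,U]$. Since $|V|\le\beta$ on $[a,b]$, (4) applies to both $[q_-(U),b]$ and $[b,q_+(U)]$. It gives
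$$X(U)+Y(U)\le CL^3t_+(U)\le CL^{3+20/3}X(\beta).$$
But (2) gives $X(U)+Y(U)\ge\frac12L^{10}X(\beta)$. This contradiction proves the theorem. ∎

**Corollary 2.** There is $\delta=\delta(s,B)>0$ with the following property. Let $w(t,q)$ be real-analytic with $|w-1|\le\delta$ on $\{|t|\le1/\delta\}\times J_s$. Then Theorem 1 also holds for
$$T_w(u)=\int_{q_-(u)}^{q_+(u)}\frac{w(u-V(q),q)}{\sqrt{u-V(q)}}\,dq .$$

**Proof.** Write $w=\sum_j w_j(q)t^j$ and $(\mathcal Kg)(q)=V'(q)\int_a^qg$. For $j\ge1$, integration by parts gives
$$\int_{q_-}^{q_+}g\,(u-V)^{j-1/2}dq=(j-\tfrac12)\int_{q_-}^{q_+}(\mathcal Kg)\,(u-V)^{j-3/2}dq.$$
So $w$ can be replaced by
$$\widetilde w(q)=\sum_{j\ge0}\Big(\prod_{i=1}^j(i-\tfrac12)\Big)\mathcal K^jw_j(q).$$
On the convex set $J_{s/2}$, the Volterra operator $\mathcal K$ satisfies $\|\mathcal K^j\|\le C^j/j!$. Hence $\widetilde w=1+O(\delta)$ there. In the coordinate $\int_a^q\widetilde w$, the function $T_w$ is the unweighted period of a potential satisfying (W) with constants $s/4$, $2B$, $L+1$. ∎

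## 4. A KAM lemma

We need a KAM theorem under Rüssmann's condition [R], uniform in an arbitrarily large linear term. We prove it by Arnold's iteration.

**Lemma 3.** Let $P\ge P_0(n)$, $e^{-P}\le r\le1$ and $\Omega\in\mathbb R^n$. Let $\Omega\cdot A+E(A)+f(A,\theta)$ be real-analytic on $|A-A_0|<r$, $|\operatorname{Im}\theta_i|<r$, with $|E|\le e^P$ and $|f|\le\exp(-P^6)$. Let $\mathcal B$ be the real ball $|A-A_0|\le r/20$, and put $\nu=\Omega+\nabla E$. Assume
$$\max_{\mathcal B}|\xi\cdot\nu|\ge e^{-P}\quad\text{for every unit }\xi\in\mathbb R^n. \tag{9}$$
Then KAM tori cover $\mathcal B\times\mathbb T^n$ up to measure $e^{-P}$.

**Proof.** *A sublevel estimate.* Let $m=\lceil4P\rceil$. Fix $\xi$ and $A\in\mathcal B$. Expand $\xi\cdot\nu$ to order $m$ along the segment from $A$ to a point realizing the maximum in (9). The remainder is at most $Ce^{2P}5^{-m}$. So $|\partial_v^j(\xi\cdot\nu)(A)|\ge e^{-2P}$ for some unit vector $v$ and some $0\le j\le m$.

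Up to a factor $4$, this inequality persists on a ball of radius $e^{-CP^2}$, and for every $\widetilde\nu$ whose directional derivatives of orders $0,\dots,m$ are within $e^{-3P}$ of those of $\nu$.

Recall that if $|g^{(j)}|\ge b$ on an interval, with $j\ge1$, then $\operatorname{meas}\{|g|\le t\}\le Cj(t/b)^{1/j}$. Covering $\mathcal B$ by the small balls gives
$$\operatorname{meas}\{A\in\mathcal B:|\xi\cdot\widetilde\nu(A)|\le t\}\le e^{CP^2}t^{1/m}\qquad(0<t\le1). \tag{10}$$
Balls with $j=0$ contribute only when $t\ge e^{-2P}/4$, in which case (10) is trivial.

*Iteration.* Set
$$\epsilon_i=e^{-(3/2)^iP^6},\quad N_i=e^{2(P+i)},\quad\gamma_i=e^{-P^3(P+i)},\quad s_i=\tfrac r2(1+2^{-i}),\quad r_0=\tfrac r4,\quad r_{i+1}=\gamma_i^2 .$$
Start with $\mathcal B_0=\mathcal B$. At stage $i$ the Hamiltonian is $\Omega\cdot A+E_i+f_i$, with $|f_i|\le\epsilon_i$ on the complex domain
$$\mathcal D_i=\{\operatorname{dist}(A,\mathcal B_i)<r_i,\ |\operatorname{Im}\theta_j|<s_i\}.$$
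Here $E_i=E+\sum_{j<i}[f_j]$, and brackets denote the average over $\theta$. Put $\nu_i=\Omega+\nabla E_i$ and
$$\mathcal B_{i+1}=\{A\in\mathcal B_i:\ |l\cdot\nu_i(A)|\ge\gamma_i\ \text{ for }l\in\mathbb Z^n,\ 0<|l|_1\le N_i\}.$$
On the $4r_{i+1}$-neighbourhood of $\mathcal B_{i+1}$ we have $\|E_i''\|\le e^{4P}$, so these divisors remain at least $\gamma_i/2$.

Solve $\nu_i\cdot\partial_\theta\chi=\sum_{0<|l|_1\le N_i}f_{i,l}e^{\mathrm il\cdot\theta}$, and use the time-one map $\Phi_i$ of $\pm\chi$ to remove these harmonics. Cauchy's estimates show that $\Phi_i$ maps $\mathcal D_{i+1}$ into $\mathcal D_i$, with
$$\|\Phi_i-\mathrm{id}\|_{C^1}\le\gamma_i^{-C}\epsilon_i,\qquad |f_{i+1}|\le\gamma_i^{-C}\big(\epsilon_i^2+\epsilon_ie^{-N_i(s_i-s_{i+1})/4}\big)\le\epsilon_{i+1}.$$
The size of $\Omega$ does not enter, because the Poisson bracket of $\chi$ with the integrable part is, up to sign, the truncated sum above.

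*Measure.* Multiply $\nabla[f_j]$ by a smooth cutoff equal to $1$ on $\mathcal B_j$ and supported in its real $r_j/2$-neighbourhood. The cutoff can be chosen so that the product has $C^m$ norm at most $\gamma_j^{-Cm}\epsilon_j$. These norms sum to less than $e^{-3P}$. So on $\mathcal B_i$ the map $\nu_i$ agrees with a map satisfying (10). With $\mathcal B_\infty=\bigcap_i\mathcal B_i$, we obtain
$$\operatorname{meas}(\mathcal B\setminus\mathcal B_\infty)\le\sum_i(3N_i)^ne^{CP^2}\gamma_i^{1/m}\le e^{-2P}.$$

The maps $\Phi_0\circ\dots\circ\Phi_i$ converge uniformly on $\mathcal B_\infty\times\{|\operatorname{Im}\theta_j|<r/2\}$, and they stay within $\sqrt{\epsilon_0}$ of the identity in $C^1$. The limit maps each $\{A\}\times\mathbb T^n$ to an invariant Lagrangian torus with frequency $\lim\nu_i(A)$. This frequency is Diophantine because $\gamma_i=N_i^{-P^3/2}$.

The approximating maps preserve volume, and volume is upper semicontinuous under Hausdorff limits of compact sets. So the tori have total measure at least $\operatorname{meas}(\mathcal B_\infty\times\mathbb T^n)$. They lie within $\sqrt{\epsilon_0}$ of $\mathcal B\times\mathbb T^n$, and the lemma follows. ∎

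## 5. The estimate away from double resonances

In this section $h''>0$ on $D$. Let $Z(K,R)$ be the set of $y\in D$ for which there are linearly independent $k,l\in\mathbb Z^n$ with
$$|k|_1,|l|_1\le K,\qquad|k\cdot\omega(y)|,\ |l\cdot\omega(y)|\le\sqrt\varepsilon R .$$
Call $y$ *$K$-resonant* if $|k\cdot\omega(y)|<\sqrt\varepsilon K^3$ for some $k\in\mathbb Z^n$ with $0<|k|_1\le K$. Put
$$\mathfrak n(y_0)=\varepsilon^{-n/2}\operatorname{meas}\big(\mathcal N\cap\{|y-y_0|\le\sqrt\varepsilon\}\big).$$

**Proposition 4.** There are $C_0,C,c>0$, depending only on $h,D,\varrho$, with the following property. Let $K\ge C_0$ be an integer, and suppose
$$K^{C_0}\le R\le\varepsilon^{-1/2},\qquad\log R\le L\le K^{1/C_0},\qquad y_0\in D\setminus Z(K,R).$$
Then
$$\mathfrak n(y_0)\le e^{-L}+K^CR^{-1}e^{-c\sqrt{\log R}} .$$
The second term can be omitted if $n=2$ or if $y_0$ is not $K$-resonant.

The proof occupies this section. We write $a\lesssim b$ for $a\le K^Cb$. The constant $C_0$ is chosen last, and the other constants do not depend on it. Note that $K$ and $R$ are tame.

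### 5.1 Normal form

We use the following consequence of [BC2, Proposition 4.1], which is restated in the appendix of [BC1].

*Let $\mathcal L\subset\mathbb Z^n$ be a lattice and $r\le\varrho/2$. Suppose $|l\cdot\omega|\ge\alpha$ on the complex ball $|y-y_0|<r$ for all $l\notin\mathcal L$ with $|l|_1\le K$, and suppose $K^2\varepsilon\le c\alpha r$. Then there is a real-analytic symplectic change of variables $\Psi$ on $|y-y_0|<r/2$, $|\operatorname{Im}x_i|<s$, such that*
$$H\circ\Psi=h+\varepsilon g+\varepsilon f_*,\qquad g=\sum_{l\in\mathcal L}g_l(y)e^{\mathrm il\cdot x},\qquad\sum_l|g_l|e^{s|l|_1}\le C,\qquad|f_*|\le Ce^{-cK}.$$
*Here $s\in(0,1]$ depends only on $\varrho$ and $n$. The map $\Psi$ moves $y$ by at most $CK\varepsilon/\alpha$, and $x$ by at most $C\varepsilon/(\alpha r)$.*

In both applications below, the displacement of $y$ is much smaller than $\sqrt\varepsilon$. By a degree argument, it suffices to bound the non-torus set of $H\circ\Psi$ in $|y-y_0|\le3\sqrt\varepsilon$.

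**The non-resonant case.** If $y_0$ is not $K$-resonant, take $\mathcal L=\{0\}$, $\alpha=\sqrt\varepsilon K^3/2$ and $r=c\sqrt\varepsilon K^2$. Put $y=y_0+\sqrt\varepsilon A$ and divide the Hamiltonian by $\varepsilon$. This changes the flow only by a constant rescaling of time.

On $|A|\le5$, the integrable part is an affine function plus a bounded one, with Hessian at least $c$ at real points. So $\xi\cdot\nu$ has derivative at least $c$ in the direction $\xi$, and (9) holds. Lemma 3 with $P=2L$, applied on boundedly many balls, gives $\mathfrak n(y_0)\le e^{-L}$.

**The resonant case.** Now let $y_0$ be $K$-resonant, with $k$ primitive. Since $y_0\notin Z(K,R)$, we can take $\mathcal L=\mathbb Zk$, $\alpha=\sqrt\varepsilon R/2$ and $r=c\sqrt\varepsilon R/K$.

Choose a unimodular integer matrix $S$ with first row $k$ and $\|S^{\pm1}\|\lesssim1$. If $n=2$, choose its second row with $1$-norm at most $K$. Put
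$$y=y_0+\sqrt\varepsilon\,S^T\mathbf p,\qquad\mathbf p=(p,I)\in\mathbb R\times\mathbb R^{n-1},\qquad(q,\varphi)=Sx .$$
After subtracting $h(y_0)$ and dividing by $\varepsilon$, the Hamiltonian is $H_0+f_*$, where
$$H_0=\hat h(\mathbf p)+G(\mathbf p,q),\qquad\hat h(\mathbf p)=\varepsilon^{-1}(h(y)-h(y_0)).$$
The function $H_0$ is holomorphic on $|\mathbf p|\le R/K^C$, $|\operatorname{Im}q|<s$. On this domain $|G|\le C$ and $\|\hat h'''\|\lesssim1/R$. At real points, $K^{-C}\le\hat h''\le K^C$. Also $\hat h_{pp}(0)\ge c$ and $|\hat h_p(0)|\le K^3$. The remainder $f_*$ is holomorphic in angle strips of width $K^{-C}$.

The vector $\Omega=\hat h_I(0)$ need not be tame, but $H_0-\Omega\cdot I$ is tame.

Shrinking the $\mathbf p$-domain by a power of $K$, we have $\partial_p^2H_0=\hat h_{pp}(0)(1+O(1/K))$. Put $\lambda=K^{C_1}/R$, with $C_1$ large. For $|I|<1/\lambda$, the function $p\mapsto H_0$ has a unique critical point $p_c(I,q)$. Its critical value differs from that of $\hat h$ by $O(1)$, since the critical value of $\hat h+tG$ has $t$-derivative $G$. Introduce
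$$v=(p-p_c)\Big(\int_0^1(1-t)\,\partial_p^2H_0(p_c+t(p-p_c),I,q)\,dt\Big)^{1/2}.$$
The inverse $p=\mathcal P(v,I,q)$ is holomorphic for $|v|,|I|<1/\lambda$ and $|\operatorname{Im}q|<s$. On this domain,
$$H_0=v^2+U(I)+V(I,q),\qquad|V|\le C,\qquad\mathcal P_v=\mu(1+O(1/K)), \tag{11}$$
where $V$ has zero mean in $q$ and $\mu=(2/\hat h_{pp}(0))^{1/2}\le C$.

Up to $O(\lambda^2)$, the Hessian $U''$ is a Schur complement of $\hat h''$. Hence, for real $|I|\lesssim1$,
$$U''\ge K^{-C},\qquad\text{and}\qquad|U'|\ge R/2\ \text{ if }n=2. \tag{12}$$
The second inequality holds because $|\Omega|>R$ when $n=2$, and $|U'-\Omega|\lesssim1$.

The region to be studied lies in the real set $\mathcal R=\{|v|,|I|\le K^C\}$. Since $\mathcal P_v\le C$, we may estimate its subsets using the measure $dv\,dI\,dq\,d\varphi$.

### 5.2 Discarding nearly critical energies

**Lemma 5.** Let $V(q)$ be real-analytic and $2\pi$-periodic, with $|V|\le C$ on $|\operatorname{Im}q|<s$. For small $z>0$ there is a set $\mathcal E\subset\mathbb R$ of measure at most $Cz\log(1/z)$ with the following property. If $e\in\mathbb R\setminus\mathcal E$, $q\in\mathbb R$ and $|V(q)-e|\le z$, then $V$ has an inverse branch through $q$, holomorphic on $|w-e|<4z$, with values within $s/4$ of $q$. In particular, $|V'(q)|\ge12z/s$.

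**Proof.** Truncate the Fourier series to a trigonometric polynomial $\Pi$ of degree $O(\log(1/z))$, with $|V-\Pi|\le z^2$ on $|\operatorname{Im}q|\le s/2$. Let $b_0$ be a large constant. Let $\mathcal E$ consist of the real numbers within $b_0z$ of a complex critical value of $\Pi$, or within $2z$ of
$$\Pi(\{q\in\mathbb R:|\Pi'(q)|\le b_0z\}).$$
There are $O(\log(1/z))$ critical values. The displayed set consists of $O(\log(1/z))$ intervals of total length at most $2\pi b_0z$. This gives the measure bound.

For $e,q$ as in the statement, $|\Pi'(q)|>b_0z$. A nonconstant real trigonometric polynomial is a proper map $\mathbb C/2\pi\mathbb Z\to\mathbb C$. So the inverse branch of $\Pi$ through $q$ extends univalently to $|w-e|<b_0z$. By Koebe's theorem, it maps $|w-e|<6z$ to within $C/b_0\le s/4$ of $q$. On that disc $V\circ\Pi^{-1}=\mathrm{id}+O(z^2)$, and inverting this map gives the required branch. The last assertion is Cauchy's estimate. ∎

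Let $\beta$ be $\lambda^2$ plus the supremum of $|V_I|$ over $|\operatorname{Im}q|\le s/2$ and complex $I$ within distance $1$ of the $I$-range of $\mathcal R$. By Cauchy's estimates, $\beta\le C\lambda$. With $C_2$ a large constant fixed in §5.4, set
$$z=e^{-3L}\quad(n=2),\qquad z=K^{C_2}\lambda\beta\quad(n\ge3).$$
In both cases $e^{-3L}\le z\le\beta$.

Apply Lemma 5 to $V(I,\cdot)$. The resulting sets $\mathcal E(I)$ depend measurably on $I$. Call a point of $\mathcal R$ *good* if $e=v^2+V(I,q)\notin\mathcal E(I)$.

**Lemma 6.** The points of $\mathcal R$ that are not good have measure at most $e^{-L}/2$ if $n=2$, and $\lesssim R^{-1}e^{-c\sqrt{\log R}}$ if $n\ge3$.

**Proof.** Put $\zeta=Cz\log(1/z)$. For fixed $(I,q)$, the discarded values of $v$ have measure at most $2\sqrt\zeta$. This settles $n=2$, since $K^C\le R^{1/4}\le e^{L/4}$.

Let $n\ge3$ and $\ell=\log R$. Then $\zeta\lesssim\ell\lambda\beta$. If $\beta\le\lambda e^{-\sqrt\ell}$, the same bound suffices.

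Otherwise, use Cauchy's estimates to write
$$V_I(I,q)=\lambda\psi(q)+O(K^C\lambda^2),\qquad\psi=V_I(0,\cdot)/\lambda,\qquad|\psi|\le C .$$
Some component $\psi_i$ has supremum at least $ce^{-\sqrt\ell}$ on $|\operatorname{Im}q|\le s/2$. It has zero mean, so the same holds for $\psi_i'$. By (Z), $|\psi_i'(q)|\ge\lambda^{1/10}$ outside a set of real $q$ of measure $Ce^{-c\sqrt\ell}$.

For the remaining $q$ we have $|\partial_{I_i}V_q|\ge\lambda^{11/10}/2$ throughout the $I$-range. Integrating first in $I_i$ gives
$$\operatorname{meas}\{(I,q):|V_q|<\lambda^{6/5}\}\lesssim e^{-c\sqrt\ell}+\lambda^{1/10}\lesssim e^{-c\sqrt\ell}.$$

Now split the discarded points into three sets.

- Those with $|V_q|<\lambda^{6/5}$ have measure $\lesssim e^{-c\sqrt\ell}\sqrt\zeta$.
- Those with $|v|\ge\lambda^{1/2}$ have measure $\lesssim\zeta\lambda^{-1/2}$, by integration first in $v$.
- For the rest, integrate first in $q$. If $|V_q|\ge\lambda^{6/5}$ somewhere, then $V(I,\cdot)$ has $O(\ell)$ intervals of monotonicity, by (Z). So these points have measure $\lesssim\lambda^{1/2}\ell\,\zeta\lambda^{-6/5}$.

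Since $\zeta\lesssim\ell\lambda^2$ and $\lambda\lesssim1/R$, the lemma follows. ∎

### 5.3 Action–angle variables near a good point

Fix a good point, with values $e_0,I_0$. Its component of the level curve $v^2+V(I_0,q)=e_0$ is either a graph over the $q$-circle (a *rotation*) or a closed curve over an interval $[a,b]$ (a *libration*).

On this curve $v^2+|V_q|\ge z$. The curve therefore has tame length. It is covered by a tame number of complex polydiscs of visible radius, on each of which either $|\partial_pH_0|$ or $|\partial_qH_0|$ has a visible lower bound. In these polydiscs, the nearby level curves are graphs, and the time form
$$dt=dq/\partial_pH_0=-dp/\partial_qH_0$$
is holomorphic and tame.

Put $\mathcal J(e,I)=\oint p\,dq$, with the orientation of the flow. The period $\mathcal J_e=\oint dt$ is tame and visible. So we can use $A=(\mathcal J/2\pi,I)$ as actions. Write $H_0=\mathsf E(A)$ and $\nu=(\nu_1,\nu')=\nabla\mathsf E$. The conjugate angles are
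$$\theta_1=\nu_1\int dt,\qquad\theta'=\varphi+\int(\nu'-\partial_IH_0)\,dt,$$
where the integrals run along level curves from a fixed transversal $q=\text{const}$.

The vector $\Omega$ cancels in $\theta'$. Thus this symplectic map is holomorphic, with tame derivatives, on a neighbourhood of visible width. The inverse of a symplectic matrix has the same norm as the matrix. By the inverse function theorem, the inverse map is therefore holomorphic on $|A-A_0|<r$, $|\operatorname{Im}\theta_i|<r$, for a visible $r$, where $A_0$ is the action of the good point.

On this domain $\mathsf E-\Omega\cdot I$ is tame, and the perturbation is at most $Ce^{-cK}$. All these bounds are uniform over good points.

### 5.4 Non-degeneracy

**Lemma 7.** There is $C$ such that, for every good point and every unit $\xi\in\mathbb R^n$, the maximum of $|\xi\cdot\nu|$ on the real ball $|A-A_0|\le r/20$ is at least $\exp(-L^C)$.

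**Proof.** Suppose $\xi\cdot\nu$ is negligible on that ball along a sequence. Write $\xi=(\xi_1,\xi')$.

*Rotations.* Write the tori as graphs $\mathbf p(q,A)$. The $q$-average of $\mathbf p$ is $(\pm A_1,I)$. Differentiate $H_0(\mathbf p(q,A),q)=\mathsf E(A)$ twice in the direction $\xi$ and integrate against $dt$. Since $\int\partial_\xi^2p\,dq=0$, we get
$$\partial_\xi^2\mathsf E\oint dt=\oint(\partial_{\mathbf p}^2H_0)\,\partial_\xi\mathbf p\cdot\partial_\xi\mathbf p\;dt .$$
Here $\partial_{\mathbf p}^2H_0\ge K^{-C}$, and the $q$-average of $\partial_\xi\mathbf p$ is a unit vector. So $\partial_\xi(\xi\cdot\nu)$ is visible, a contradiction.

*Librations.* Define $W$ and $W_1$ by
$$W(v^2,I,q)=\frac{\mathcal P(v,I,q)-\mathcal P(-v,I,q)}{v},\qquad W_1(v^2,I,q)=\frac{\mathcal P_v(v,I,q)+\mathcal P_v(-v,I,q)}{2}.$$
Put $t=e-V(I,q)$. With integrals taken between the turning points,
$$\mathcal J=\int\sqrt t\,W\,dq,\qquad\mathcal J_e=\int\frac{W_1}{\sqrt t}\,dq,\qquad\mathcal J_I=\int\frac{tW_I-V_IW_1}{\sqrt t}\,dq. \tag{13}$$

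Consider the images of the disc $|w-e_0|\le z$ under the inverse branches through $a$ and $b$ given by Lemma 5. They are disjoint closed Jordan discs, symmetric about the real axis. On the rest of $[a,b]$ we have $V(I_0,\cdot)\le e_0-z$.

The boundary of a thin neighbourhood of these discs and of $[a,b]$ is a contour of bounded length in $|\operatorname{Im}q|<s/2$. It encloses no zeros of $V(I_0,\cdot)-e_0$ other than $a,b$, and $|V(I_0,\cdot)-e_0|\ge z/2$ on it. Writing $\mathcal J$ as an integral over this contour shows that $\mathcal J$ is holomorphic and tame on
$$|e-e_0|<z/8,\qquad|I-I_0|<z/(8\beta). \tag{14}$$

Consider
$$F:=\mathcal J_e\;\xi\cdot\nu=2\pi\xi_1+(\xi'\cdot\nabla U)\,\mathcal J_e-\xi'\cdot\mathcal J_I .$$
The number $\xi'\cdot\Omega$ is tame, because $\xi\cdot\nu$ is negligible and $\nu-(0,\Omega)$ is tame. So the right side is tame on the domain (14), shrunk by any fixed factor. By (P), applied along lines through the centre, $F$ is negligible at the real points of (14) with both radii halved.

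We can choose a real $I_1$ with $|I_1-I_0|\le z/(32\beta)$ such that
$$\kappa:=\xi'\cdot\nabla U(I_1)\quad\text{satisfies}\quad|\kappa|\ge K\lambda|\xi'|. \tag{15}$$
If $n=2$ or $\xi'=0$, take $I_1=I_0$ and use (12). Otherwise, the convexity in (12) shows that one of the points $I_0\pm K^{C_2}\lambda\xi'/(32|\xi'|)$ works, provided $C_2$ is large. This fixes $C_2$.

If $\kappa$ were negligible, then $\xi'$ would be negligible by (15), and $|F(e_0,I_1)|$ would tend to $2\pi$. So we may assume that $|\kappa|$ is visible. By (13),
$$\frac{F(e,I_1)-2\pi\xi_1}{\kappa\mu}=\int\frac{w(t,q)}{\sqrt t}\,dq,\qquad w=\frac{(\kappa+\xi'\cdot V_I)W_1-t\,\xi'\cdot W_I}{\kappa\mu}. \tag{16}$$
By (11) and Cauchy's estimates, $W_1=\mu(1+O(1/K))$, $|V_I|\le C\lambda$ and $|W_I|\le C\mu\lambda$. Together with (15), these give
$$w=1+O(K^{-1/2})\qquad(|t|\le\sqrt K,\ |\operatorname{Im}q|<s).$$

In passing from $I_0$ to $I_1$, the potential changes by at most $z/32$ on $|\operatorname{Im}q|\le s/2$. By Lemma 5, the well persists and
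$$|V(I_1,\cdot)-e_0|+|V_q(I_1,\cdot)|\ge z/2\ge e^{-4L}\quad\text{on }\mathbb R .$$
Take for $J$ an interval of length $2\pi$ that contains the well and joins two global maxima of $V(I_1,\cdot)$. Then $V(I_1,\cdot)-e_0$ satisfies (W) with $4L$ in place of $L$.

By Corollary 2, the integral in (16) has visible oscillation on $[e_0,e_0+e^{-12L}]$. But the left side of (16) has negligible oscillation there. This is a contradiction. ∎

**End of the proof of Proposition 4.** Take $P=L^{C'}$, with $C'$ large. For $C_0$ large we have $Ce^{-cK}\le\exp(-P^6)$. By Lemma 7, Lemma 3 applies in every chart of §5.3.

Each good point is thus the centre of a ball of uniform visible radius in which the non-torus set has measure at most $e^{-P}$. A tame number of these balls, independent of $C'$, covers the good set. For $C'$ large, their total contribution is at most $e^{-L}/2$. Lemma 6 bounds the rest. ∎

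## 6. Proofs of Theorems A, B and C

**Reduction to convex $h$.** By (Q) and compactness, $h''+b\,\omega\otimes\omega$ is positive definite on $D$ for large $b$. So $e^{bh}$ has positive definite Hessian. The Hamiltonian $e^{bH}=e^{bh}+O(\varepsilon)$ has the same KAM tori as $H$. After multiplying $\varepsilon$ by a constant, we may therefore assume $h''>0$.

Let $\mathcal Y$ be a maximal $\sqrt\varepsilon$-separated subset of $D$. Then
$$\operatorname{meas}\mathcal N\le\varepsilon^{n/2}\sum_{y_0\in\mathcal Y}\mathfrak n(y_0),\qquad\#\mathcal Y\le C\varepsilon^{-n/2},\qquad\mathfrak n\le C. \tag{17}$$

**Proof of Theorem A.** Let $k,l$ be independent integer vectors of $1$-norm at most $K$, and let $t,t'\ge K$. The map $\omega$ is a local diffeomorphism near $D$, and $|k\wedge l|\ge1$. Comparing volumes gives
$$\varepsilon^{n/2}\,\#\{y_0\in\mathcal Y:\ |k\cdot\omega(y_0)|\le\sqrt\varepsilon\,t,\ |l\cdot\omega(y_0)|\le\sqrt\varepsilon\,t'\}\le C\varepsilon\,tt'. \tag{18}$$
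If only the first condition is imposed, the bound is $C\sqrt\varepsilon\,t$.

Fix a large constant $R_0$, and put
$$R_j=2^jR_0,\qquad K_j=\big\lceil\exp\big((\log R_j)^{1/4}\big)\big\rceil,\qquad L_j=3\log R_j .$$
Let $m$ be the last index with $R_m\le\varepsilon^{-1/2}$. For $0\le j\le m$, these parameters satisfy the hypotheses of Proposition 4. Put $Z_j=Z(K_j,R_j)$ for $j\le m$, and $Z_{m+1}=D$.

By (18), the points of $\mathcal Y\cap Z_0$ contribute at most $C\varepsilon$ to (17).

For $j<m$, summing (18) over $k,l$ gives
$$\varepsilon^{n/2}\,\#(\mathcal Y\cap Z_{j+1})\le\varepsilon K_j^CR_j^2 .$$
If a point of $Z_{j+1}$ is $K_j$-resonant with vector $k$, then one of the two vectors placing it in $Z_{j+1}$ is independent of $k$. Hence
$$\varepsilon^{n/2}\,\#\{y_0\in\mathcal Y\cap Z_{j+1}:\ y_0\text{ is }K_j\text{-resonant}\}\le\varepsilon K_j^CR_j .$$
Both bounds also hold for $j=m$, by (17) and the one-condition form of (18), because $\sqrt\varepsilon R_m>1/2$.

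Applying Proposition 4 on each $Z_{j+1}\setminus Z_j$, we obtain
$$\operatorname{meas}\mathcal N\le C\varepsilon+\varepsilon\sum_{j\ge0}K_j^C\Big(R_j^{-1}+e^{-c\sqrt{\log R_j}}\Big).$$
The series converges, since $\log K_j=O((1+j)^{1/4})$ and $\log R_j\ge j\log2$. ∎

**Proof of Theorem B.** Take $R=\varepsilon^{-1/4}$, $K=\lfloor R^{1/C_0}\rfloor$ and $L=K^{1/C_0}$. At a point of $Z(K,R)$, Cramer's rule gives $|\omega|\le CK\sqrt\varepsilon R$, which tends to $0$ with $\varepsilon$. So $Z(K,R)$ is empty for small $\varepsilon$, as in [BC1]. Proposition 4 and (17) give $\operatorname{meas}\mathcal N\le Ce^{-L}$. Any $a<1/(4C_0^2)$ works. ∎

**Proof of Theorem C.** By the theorem of Kuksin and Pöschel [KP], $F_\varepsilon$ is, for small $\varepsilon$, the time-one map of a real-analytic Hamiltonian $h(y)+\varepsilon f_\varepsilon(y,x,t)$ that is $1$-periodic in $t$. The function $f_\varepsilon$ is uniformly bounded on a complex neighbourhood independent of $\varepsilon$.

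Add a variable $\eta$ conjugate to $t$. The integrable part $h(y)+\eta$ satisfies (Q) and has nonzero frequency. After rescaling the period of $t$, Theorem A applies with $n=d+1$, and Theorem B applies if $d=1$. We use them on a ball slightly larger than $D$, times the interval $-1\le\eta\le2$.

On a KAM torus $\dot t=1$, so $t$ is an affine function of the linearizing angles. The section $t=0$ is therefore a finite union of $d$-tori, on each of which an iterate of the return map is a minimal translation. These tori embed in $(y,x)$-space, since the energy determines $\eta$.

Suppose $(y,x)$ lies on no torus of the kind described in Theorem C. Then its suspended orbit segments, with initial value $\eta\in[0,1]$ and $0\le t<1$, meet no KAM torus. The flow preserves volume, so the measure bounds pass to $F_\varepsilon$.

For the standard map, take $D=[0,2\pi]$. On each curve just found, the tangential Lyapunov exponent is zero. By area preservation, so is the other. The exponents are uniformly bounded elsewhere, so Ruelle's inequality gives the entropy bound, after decreasing $a$. ∎
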